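\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Diffusion in periodic potentials at small friction\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an invariance principle for the Langevin equation in a smooth periodic potential on
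$\R^d$ which is uniform in the friction $\gamma\in(0,\infty)$ and allows deterministic initial
data. The diffusion matrix satisfies $\gamma D_\gamma\to D^*$ as $\gamma\to0$, where $D^*$ is
determined by the $H^1$ first integrals of the Hamiltonian flow. The small friction and
homogenization limits can therefore be taken jointly, at any relative speed. This covers the whole
range of scalings conjectured by Hairer and Pavliotis for $d=1$. We show that $D^*$ is positive
definite for every potential if $d\le2$, and that $D_\gamma=\gamma^{-1+o(1)}$ in every dimension,
which rules out the smaller exponents suggested by simulations. For $d\ge3$ the $o(1)$ cannot be
removed uniformly in the potential: arbitrarily weak potentials can make an eigenvalue of $D^*$
arbitrarily small.
\end{abstract}

\section{Introduction and Main Results}

A particle moving in a crystal and coupled to a heat bath is commonly described by the Langevin
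equation
\begin{equation}\label{e:lang}
dq=p\,dt,\qquad dp=-\nabla V(q)\,dt-\gamma p\,dt+\sqrt{2\gamma\beta^{-1}}\,dW .
\end{equation}
Here $V$ is a smooth function on $\T^d=\R^d/\Z^d$, $\gamma>0$ is the friction, and $W$ is a
standard Brownian motion in $\R^d$. We set $\beta=1$. This is no restriction, since passing to
$q(\sqrt\beta\,t)$ replaces $(V,\gamma,\beta)$ by $(\beta V,\sqrt\beta\gamma,1)$.

Let $H=|p|^2/2+V$, and let $\mu\propto e^{-H}dq\,dp$ be the invariant probability measure on
$\T^d\times\R^d$. We write $\scal{\cdot,\cdot}$ and $\|\cdot\|$ for the scalar product and norm of
$L^2(\mu)$. The generator of \eqref{e:lang} is $\gamma L_\gamma$, where
\[
L_\gamma=\gamma^{-1}\cA+\Delta_p-p\cdot\nabla_p,\qquad \cA=p\cdot\nabla_q-\nabla V\cdot\nabla_p .
\]
For fixed $\gamma$, the process $\eps q(t/\eps^2)$ converges to $\sqrt{2D_\gamma}\,W$ as
$\eps\to0$ \cite{Rod,HP04}. The symmetric matrix $D_\gamma$ is given by
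\begin{equation}\label{e:cell}
e\cdot D_\gamma e=\gamma^{-1}\scal{e\cdot p,\,e\cdot\phi_\gamma},\qquad
-L_\gamma\phi_\gamma=p,\qquad \int\phi_\gamma\,d\mu=0 .
\end{equation}

Hairer and Pavliotis \cite{HP} studied how this limit depends on $\gamma$ when $d=1$. Using
Freidlin--Wentzell averaging \cite{FW}, they showed that $\gamma D_\gamma$ has a limit $D^*>0$ as
$\gamma\to0$, and that both iterated limits of $\eps\gamma q(t/(\gamma\eps^2))$ equal
$\sqrt{2D^*}\,W$. They obtained the same limit along $\eps=\gamma^\alpha$ for $\alpha>1/2$ and
stationary initial data. They conjectured that smaller positive $\alpha$ are also admissible, and
they left open the case of deterministic initial data.

For non-separable potentials in dimension $d\ge2$, even the order of magnitude of $D_\gamma$ has,
as far as we know, remained open; see the account by Pavliotis, Stoltz and Vaes \cite{PSV}.
Simulations in $d=2$ have suggested $D_\gamma\sim\gamma^{-\sigma}$ with $\sigma=1/2$ \cite{CBY},
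with $\sigma\le1/3$ \cite{BF}, or with $\sigma$ depending on the potential \cite{PSV}.

This paper treats both questions. Put $\ell_\gamma=\max(1,\gamma^{-1})$,
$\tau_\gamma=\max(\gamma,\gamma^{-1})$ and
\[
q^{\eps,\gamma}(t)=\eps\,\ell_\gamma^{-1}\bigl(q(\tau_\gamma t/\eps^2)-q(0)\bigr).
\]
Let $\cK$ be the space of $\psi\in L^2(\mu)$ with $\nabla_p\psi\in L^2(\mu)$ and $\cA\psi=0$ in
the sense of distributions. Define symmetric matrices $D^*=D^*(V)$ and $\bar D$ by
\begin{equation}\label{e:var}
e\cdot D^*e=\sup_{\psi\in\cK}\bigl(2\scal{e\cdot p,\psi}-\|\nabla_p\psi\|^2\bigr),\qquad
e\cdot\bar De=\min_{\chi\in C^\infty(\T^d)}\|e+\nabla\chi\|^2 .
\end{equation}
The second is the diffusion matrix of the overdamped equation. We denote by $\varrho$ the
Prokhorov distance between laws on $C([0,T],\R^d)$, for an arbitrary fixed $T$.

\begin{theorem}\label{t:main}
Let $d\ge1$, $V\in C^\infty(\T^d)$ and $R_\eps=o(1/\eps)$. Then
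\begin{equation}\label{e:uniform}
\lim_{\eps\to0}\ \sup_{\gamma>0}\ \sup_{q(0)\in\R^d,\ |p(0)|\le R_\eps}
\varrho\bigl(q^{\eps,\gamma},\sqrt{2\gamma D_\gamma}\,W\bigr)=0 .
\end{equation}
Moreover,
\begin{equation}\label{e:limits}
D^*\le\gamma D_\gamma\le\bar D\le I,\qquad
\lim_{\gamma\to0}\gamma D_\gamma=D^*,\qquad \lim_{\gamma\to\infty}\gamma D_\gamma=\bar D .
\end{equation}
In particular, for every initial law, $\eps\gamma q(t/(\gamma\eps^2))$ converges weakly to
$\sqrt{2D^*}\,W$ as $(\eps,\gamma)\to(0,0)$, and $\eps q(\gamma t/\eps^2)$ converges weakly to
$\sqrt{2\bar D}\,W$ as $(\eps,\gamma)\to(0,\infty)$. No relation between $\eps$ and $\gamma$ is
required.
\end{theorem}

\begin{remark}
For $d=1$, the choice $\eps=\gamma^\alpha$ proves the conjecture of \cite{HP}. The range of scales
is optimal, since the limit $\gamma\to0$ at fixed $\eps$ is not Brownian \cite[Section 2]{HP}. So
is the condition on $R_\eps$: if $V=0$ and $\gamma\le1$, then
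$\E q^{\eps,\gamma}(t)=\eps p(0)(1-e^{-t/\eps^2})$.
\end{remark}

The second result concerns the size of the diffusion matrix. A subset of $C^\infty(\T^d)$ is
called bounded if it is bounded in every $C^m$.

\begin{theorem}\label{t:size}
Let $\cB\subset C^\infty(\T^d)$ be bounded.
\begin{itemize}
\item[(a)] If $d\le2$, there is $c>0$ such that $D^*(V)\ge cI$ for all $V\in\cB$. Hence
$c\gamma^{-1}I\le D_\gamma\le\gamma^{-1}I$ for all $\gamma>0$.
\item[(b)] For every $d$ and $\eta>0$ there is $c_\eta>0$ such that
$c_\eta\gamma^{-1+\eta}I\le D_\gamma\le\gamma^{-1}I$ for all $V\in\cB$ and $\gamma\le1$.
\item[(c)] Statement (a) is false for every $d\ge3$. There is a sequence $V_n\to0$ in
$C^\infty(\T^d)$ with $e_1\cdot D^*(V_n)e_1\to0$, although $D^*(0)=I$. For $d=3$ the whole matrix
$D^*(V_n)$ tends to $0$.
\end{itemize}
\end{theorem}

Thus $\sigma=1$ for every smooth potential in every dimension. The lower bounds come from
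invariant tori at high energy. Their Gibbs weight may be tiny, so other exponents may well be seen
over a finite range of $\gamma$. Part (b) also yields a nondegenerate limit in every dimension.

\begin{corollary}\label{c:alpha}
For every $d\ge1$, every $\alpha>0$ and every initial law, the process
\[
(2\gamma D_\gamma)^{-1/2}\,\gamma^{1+\alpha}q(t/\gamma^{1+2\alpha})
\]
converges weakly to a standard Brownian motion as $\gamma\to0$.
\end{corollary}

\begin{remark}
We do not decide whether $D^*(V)$ can be singular for a single smooth potential when $d\ge3$. Nor
do we decide the uniform $L^4$ bound on $\partial_p\phi_\gamma$ conjectured in \cite{HP}. Our
proof avoids it, since it only needs moments of the time integral of $|\nabla_p\phi_\gamma|^2$.
\end{remark}

Two estimates on the semigroup $\cP_t=e^{t\gamma\tau_\gamma L_\gamma}$ underlie
Theorem~\ref{t:main}. The first is known \cite[Theorem 1]{RS}, and is proved by the method of
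\cite{DMS}:
\begin{equation}\label{e:gap}
\|\cP_tf\|\le Ce^{-ct}\|f\|\qquad\text{for all $\gamma>0$, $t\ge0$ and $f$ with }\int f\,d\mu=0 .
\end{equation}
The constants depend on $V$ only through the Poincar\'e constant of $e^{-V}dq$ and a bound on
$\|V\|_{C^2}$, so they are uniform on $\cB$. The second estimate handles deterministic initial
data.

\begin{proposition}\label{p:density}
The law of $(q,p)(\tau_\gamma)$ on $\T^d\times\R^d$ has a density whose norm in $L^2(dq\,dp)$ is
bounded independently of $\gamma>0$ and of the initial point.
\end{proposition}

Density bounds that are uniform in the small noise limit were obtained by Moser iteration in
\cite{BL,EHL}; we give a short direct proof of the version needed here. The statements about
$\bar D$ in \eqref{e:limits} are known \cite{HP,PSV}. The formula for $D^*$ and its proof are
adapted from the theory of strong incompressible drifts, in particular from Zlato\v s \cite{Zla};
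see also \cite{BHN}, and \cite{MSV} for a small inertia problem. Theorem~\ref{t:size}(a,b) rests on
P\"oschel's form of the KAM theorem \cite{Pos}. Part (c) uses the heteroclinic connections of
Arnold's instability mechanism \cite{Arn}.

Section~\ref{s:matrix} proves \eqref{e:limits}. Sections~\ref{s:kam} and~\ref{s:weak} prove
Theorem~\ref{t:size}. The limit theorems are proved in Section~\ref{s:joint}, and
Proposition~\ref{p:density} in Section~\ref{s:density}. Constants $c,C$ never depend on $\gamma$.

\section{The Effective Diffusion Matrix}\label{s:matrix}

Fix a unit vector $e$ and write $\phi=e\cdot\phi_\gamma$. By \eqref{e:gap}, $\phi$ exists in
$L^2(\mu)$ and $\|\phi\|\le C$ for $\gamma\le1$. It is smooth by hypoellipticity. We often use the
Gaussian integration by parts formula $\scal{e\cdot p,\psi}=\scal{e,\nabla_p\psi}$. It shows that
the supremum in \eqref{e:var} is the squared norm of the projection of $e$ onto the closure of
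$\nabla_p\cK$, so it is indeed a quadratic form in $e$.

\begin{lemma}\label{l:weak}
One has $\gamma\,e\cdot D_\gamma e=\|\nabla_p\phi\|^2$. If $\psi$, $\nabla_p\psi$ and $\cA\psi$
belong to $L^2(\mu)$, then
\begin{equation}\label{e:weak}
\scal{\nabla_p\phi,\nabla_p\psi}+\gamma^{-1}\scal{\phi,\cA\psi}=\scal{e\cdot p,\psi}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\phi$ is smooth and $\cA$ is antisymmetric, \eqref{e:weak} holds when $\psi$ has compact
support. Let $h_R=h(H/R)$, where $h\in C_c^\infty(\R)$ equals $1$ near $0$. Then $\cA h_R=0$ and
$|\nabla_ph_R|\le CR^{-1/2}$. The choice $\psi=h_R^2\phi$ gives
\[
\|\nabla_p(h_R\phi)\|^2=\scal{e\cdot p,h_R^2\phi}+\|\phi\nabla_ph_R\|^2 ,
\]
and the first claim follows as $R\to\infty$. For the second, apply \eqref{e:weak} to $h_R\psi$ and
let $R\to\infty$.
\end{proof}

\subsection{Large $\gamma$ asymptotics}

Let $\chi$ be the minimizer in \eqref{e:var} and let $v=e+\nabla\chi$. Then
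$\operatorname{div}v=\nabla V\cdot v$ and $\scal{e,v}=\|v\|^2=e\cdot\bar De\le1$. Taking
$\psi=\chi$ in \eqref{e:weak} gives $\scal{\nabla_p\phi,\nabla\chi}=0$. Therefore
\[
\|\nabla_p\phi\|^2=\scal{\nabla_p\phi,e}=\scal{\nabla_p\phi,v},
\]
and $\gamma D_\gamma\le\bar D$ by Cauchy--Schwarz. Next take $\psi=p\cdot v$. Then
$\cA\psi=\sum_{i,j}(p_ip_j-\delta_{ij})\partial_iv_j$, so
$\scal{\phi,\cA\psi}=\sum_{i,j}\scal{\partial_{p_i}\phi,p_j\partial_iv_j}$ is bounded in $\gamma$.
Now \eqref{e:weak} reads $\gamma\,e\cdot D_\gamma e=e\cdot\bar De+O(\gamma^{-1})$.

\subsection{Small $\gamma$ asymptotics}

For $\psi\in\cK$, equation \eqref{e:weak} becomes
$\scal{\nabla_p\phi,\nabla_p\psi}=\scal{e\cdot p,\psi}$. Hence
\begin{equation}\label{e:pyth}
2\scal{e\cdot p,\psi}-\|\nabla_p\psi\|^2=\|\nabla_p\phi\|^2-\|\nabla_p(\phi-\psi)\|^2 ,
\end{equation}
which gives $D^*\le\gamma D_\gamma$.

Every sequence $\gamma\to0$ has a subsequence along which $(\phi,\nabla_p\phi)$ converges weakly
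to some $(\phi_0,\nabla_p\phi_0)$. Multiplying \eqref{e:weak} by $\gamma$ shows that
$\cA\phi_0=0$, so $\phi_0\in\cK$. Also $\scal{\nabla_p\phi_0,\nabla_p\psi}=\scal{e\cdot p,\psi}$
for $\psi\in\cK$, so \eqref{e:pyth} holds with $\phi_0$ in place of $\phi$. Thus $\phi_0$ attains
the supremum in \eqref{e:var}, and along the subsequence
\[
\gamma\,e\cdot D_\gamma e=\scal{e\cdot p,\phi}\longrightarrow
\scal{e\cdot p,\phi_0}=\|\nabla_p\phi_0\|^2=e\cdot D^*e .
\]
This proves \eqref{e:limits}.

\section{Lower Bounds on the Diffusion Matrix}\label{s:kam}

Constants in this section are uniform in $V\in\cB$ and in the unit vector $e$. By \eqref{e:var},
\begin{equation}\label{e:test}
e\cdot D^*e\ge\scal{e\cdot p,\psi}^2/\|\nabla_p\psi\|^2\qquad(\psi\in\cK,\ \nabla_p\psi\ne0).
\end{equation}
If $d=1$, take $\psi=\mathbf 1_{p>0}\,h(H)$, where $h\ge0$ is a bump function supported above
$\sup_{\cB}\max V$. This proves (a) and (b), so we assume from now on that $d\ge2$. We use the
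following case of \cite[Theorem A]{Pos}.

\begin{theorem}[P\"oschel]\label{t:kam}
Let $B\subset\R^d$ be an open ball and let $\kappa,\delta>0$. Let $\Omega\subset B$ be a compact
set of vectors satisfying
\begin{equation}\label{e:dioph}
|k\cdot\omega|\ge\kappa|k|^{-d}\qquad\text{for all }k\in\Z^d\setminus\{0\}.
\end{equation}
If $\lambda$ is large enough, then for every $V\in\cB$ there is a $C^\infty$ embedding
$\Psi\colon\T^d\times B\to\T^d\times\R^d$, $\delta$-close to the identity in $C^1$, such that
$t\mapsto\Psi(\theta+t\omega,\omega)$ is a trajectory of the Hamiltonian
$|p|^2/2+\lambda^{-2}V$ for all $(\theta,\omega)\in\T^d\times\Omega$. Each $C^m$ norm of $\Psi$ is
bounded uniformly in $V\in\cB$.
\end{theorem}

After permuting coordinates and changing the sign of $e$, we may assume that
$e\cdot e_1\ge d^{-1/2}$. Let $B$ have centre $e_1$ and radius $\rho=1/(4\sqrt d)$. Let $\Omega$
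consist of the $\omega$ with $|\omega-e_1|\le\rho/2$ that satisfy \eqref{e:dioph}. For small
$\kappa$ it has positive measure. Fix a small $\delta<\rho$ and then a large $\lambda$. On the set
$U=\{(q,p):(q,p/\lambda)\in\Psi(\T^d\times B)\}$ define
\[
F(q,p)=\omega\qquad\text{if }(q,p/\lambda)=\Psi(\theta,\omega).
\]
Up to a change of time, the map $p\mapsto p/\lambda$ conjugates the flow of $H$ to that of
$|p|^2/2+\lambda^{-2}V$. Hence
\begin{equation}\label{e:F}
\cA F=0\ \text{ on }F^{-1}(\Omega),\qquad\quad
|F-p/\lambda|\le\delta\ \text{ and }\ e\cdot p\ge\frac{\lambda}{2\sqrt d}\ \text{ on }U .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:size}(a)]
Let $d=2$. For small $\kappa$, the compact set of slopes
\[
S=\{s:\ |s|\le\rho/8,\ |k_1+k_2s|\ge2\kappa|k|^{-2}\text{ for all }k\in\Z^2\setminus\{0\}\}
\]
has positive measure. The function
\[
f(s)=\min\bigl(|S\cap(-\infty,s]|,\ |S\cap[s,\infty)|\bigr)
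\]
is Lipschitz, nonnegative, not identically zero, and supported in $[-\rho/8,\rho/8]$. Its
derivative vanishes outside $S$. Let $h\ge0$ be smooth, equal to $1$ on $\{|r-1|\le\rho/16\}$ and
supported in $\{|r-1|\le\rho/8\}$. Set
\[
\psi=f(F_2/F_1)\,h(2H/\lambda^2)\ \text{ on }U,\qquad \psi=0\ \text{ elsewhere}.
\]

Suppose that $|F_2/F_1|\le\rho/8$ and $h(2H/\lambda^2)\neq0$. For small $\delta$ and $1/\lambda$
we then have $\bigl||F|-1\bigr|\le\rho/4$, and so $|F-e_1|\le\rho/2$. This shows that $\psi$ has
compact support in $U$, so it is Lipschitz and $\|\nabla_p\psi\|\le C$. It also shows that
$F\in\Omega$ at every such point with $F_2/F_1\in S$. By \eqref{e:F},
\[
\cA\psi=f'(F_2/F_1)\,\cA(F_2/F_1)\,h(2H/\lambda^2)=0\quad\text{almost everywhere}.
\]
Thus $\psi\in\cK$.

Finally, $\psi\ge0$, and $\psi\ge\frac12\max f$ wherever $\bigl||F|-1\bigr|\le\rho/64$ and
$f(F_2/F_1)\ge\frac12\max f$. This set has $\mu$-measure at least $c$. Hence
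$\scal{e\cdot p,\psi}\ge c$ by \eqref{e:F}, and \eqref{e:test} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:size}(b)]
Let $\omega_0$ be a Lebesgue density point of $\Omega$. A smooth function that vanishes on
$\Omega$ vanishes to infinite order at $\omega_0$. Indeed, its first nonzero Taylor term would
otherwise keep it nonzero on a truncated open cone with vertex $\omega_0$. Applying this to
$\cA F$ in the coordinates $(\theta,\omega)$, for each $\theta$, we get
\[
|\cA F|\le C_N|F-\omega_0|^N\qquad\text{for every }N .
\]
Let $h\ge0$ be a bump function on the unit ball, and put $\psi=h((F-\omega_0)/r)$ with
$r<\rho/4$. Then
\[
\scal{e\cdot p,\psi}\ge cr^d,\qquad \|\nabla_p\psi\|\le Cr^{d/2-1},\qquad
\|\cA\psi\|\le C_Nr^{N-1}.
\]
Since $\|\phi\|\le C$, equation \eqref{e:weak} gives
\[
cr^d\le Cr^{d/2-1}\|\nabla_p\phi\|+C_N\gamma^{-1}r^{N-1}.
\]
Choose $N$ with $(N-1-d)\eta\ge d+2$, and put $r=r_0\gamma^{\eta/(d+2)}$. For small $r_0$ the last
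term is at most $cr^d/2$. Therefore
$\gamma\,e\cdot D_\gamma e=\|\nabla_p\phi\|^2\ge cr^{d+2}=c_\eta\gamma^\eta$.
\end{proof}

\section{Weak Potentials: The $d\ge3$ Case}\label{s:weak}

It suffices to prove Theorem~\ref{t:size}(c) for $d=3$, because coordinates on which $V$ does not
depend decouple in \eqref{e:lang}. We construct weak potentials with invariant hypersurfaces near
many resonances $\{k\cdot p=0\}$. These hypersurfaces have measure zero, but elements of $\cK$
have traces on them, and the traces turn out to be functions of the energy.

\begin{lemma}\label{l:H1}
Every $\psi\in\cK$ is invariant under the Hamiltonian flow and satisfies
$\|\nabla_q\psi\|\le C\|\nabla_p\psi\|$, where $C$ depends only on a bound for $\|V\|_{C^2}$.
\end{lemma}

\begin{proof}
Let $\Theta_t=(q_t,p_t)$ be the flow. It is smooth and preserves $\mu$, and $\cA\psi=0$ gives
$\psi=\psi\circ\Theta_t$. Differentiating in the sense of distributions,
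\[
\nabla_p\psi=(\partial_pq_t)^{\mathsf T}(\nabla_q\psi)\circ\Theta_t
+(\partial_pp_t)^{\mathsf T}(\nabla_p\psi)\circ\Theta_t .
\]
Here $\partial_pq_t=tI+O(t^3)$ and $\partial_pp_t=I+O(t^2)$, uniformly on phase space. Fix a small
$t>0$ and solve for $(\nabla_q\psi)\circ\Theta_t$.
\end{proof}

We also use the following standard facts.
\begin{itemize}
\item[(S1)] An $H^1_{\rm loc}$ function has an $H^{1/2}_{\rm loc}$ trace on every smooth
hypersurface, and the trace map is compact into $L^2_{\rm loc}$. For $s\in\{1/2,1\}$, an
$H^s_{\rm loc}$ function restricts to an $H^s_{\rm loc}$ function on almost every leaf of a smooth
foliation. For $s=1$ these restrictions are compatible with traces on transverse hypersurfaces.
\item[(S2)] A piecewise constant $H^{1/2}$ function of one variable has no jumps. If an $H^1$
function on a disc has constant traces on two radii, the constants agree. (Otherwise its Dirichlet
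integral over the circle of radius $r$ would be at least $c/r$.)
\end{itemize}

\subsection{Construction of the potentials}

Let $k_1,k_2,\dots$ list the primitive vectors of $\Z^2\times\{0\}$, one from each pair $\pm k$.
For $k=k_j$ we use the coordinate $x=k\cdot q/|k|$ and orthonormal coordinates $z=(z_1,z_2)$ on
$k^\perp$ with $z_2=q_3$. Put $a=1/|k|$ and $\T_k=k^\perp/(k^\perp\cap\Z^3)$. We work on the cover
$\R\times\T_k$ of $\T^3$; the slab $\{0<x<a\}$ embeds in $\T^3$. For $n\ge2$ let
\[
K=\{\xi\in k^\perp:\ |\xi_1|>1/n,\ |\xi|<n\}.
\]

\begin{proposition}\label{p:web}
For each $n\ge2$ there is $V_n\in C^\infty(\T^3)$ with $\|V_n\|_{C^n}\le1/n$ and the following
property. For every $k\in\{k_1,\dots,k_n\}$ there is a smooth map
$P\colon\{0<x<a/2\}\times K\to\R^3$ with $\|P(q,\xi)-\xi\|_{C^1}\le1/n$ such that, for each
$\psi\in\cK$, the trace $\psi(q,P(q,\xi))$ depends only on $|\xi|$ and $\sgn\xi_1$.
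\end{proposition}

\begin{proof}
We take
\[
V_n=-\delta^2G+w,\qquad G(q)=\prod_{j\le n}\sin^2(\pi k_j\cdot q),\qquad
w\in C_c^\infty(\{G>0\}),
\]
where first $\delta$ and then $w$ are chosen small. Fix $k=k_j$. Both $V_n$ and $\nabla V_n$
vanish on $\{x\in a\Z\}$. For $\xi\in K$, the tori $\{x=0,\,p=\xi\}$ and $\{x=a,\,p=\xi\}$ are
therefore invariant, with energy $|\xi|^2/2$ and flow $\dot z=\xi$.

\medskip\noindent\emph{Step 1: invariant manifolds.}
Let $w=0$. The system is then the product of free motion in $z_2$ and a planar system in
$(x,z_1)$. On the planar energy level $\xi_1^2/2$, write $\dot x=\delta v$ and use $z_1$ as time:
\[
\frac{dx}{dz_1}=\frac{\delta v}{\zeta},\qquad
\frac{dv}{dz_1}=\frac{\delta\,\partial_xG(x,z_1)}{\zeta},\qquad
\zeta=\sgn(\xi_1)\sqrt{\xi_1^2+2\delta^2G-\delta^2v^2}.
\]
This is in the standard form for periodic averaging \cite[Section 4.1]{GH}. In the time
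$\delta z_1/\xi_1$, the averaged system is $x'=v$, $v'=\bar G'(x)$, where $\bar G$ is the mean of
$G$ over $z_1$. The function $\bar G$ is $\sin^2(\pi x/a)$ times a positive function. So the
averaged system has hyperbolic saddles at $(0,0)$ and $(a,0)$, joined by the curve
$v=\sqrt{2\bar G(x)}$.

Consider the map that advances $z_1$ by the multiple of its period closest to $1/\delta$. It fixes
both saddles. By the averaging theorem, it converges as $\delta\to0$ to the time $1/\xi_1$ map of
the averaged system. The convergence is locally uniform with all derivatives, including those in
$\xi_1$. By the stable manifold theorem with parameters, the two planar periodic orbits are
hyperbolic for small $\delta$, and compact pieces of their invariant manifolds converge in $C^1$
to the averaged ones.

Restoring $z_2$, we obtain an unstable manifold $W^u(\xi)$ of the torus at $x=0$ and a stable
manifold $W^s(\xi)$ of the torus at $x=a$. They are graphs
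\[
p=P^u(q,\xi)\ \text{ over }|x|<3a/4,\qquad p=P^s(q,\xi)\ \text{ over }|x-a|<3a/4 .
\]
The maps $P^{u,s}$ are smooth, and $\|P^{u,s}-\xi\|_{C^1}=O(\delta)$ in the variables $(q,\xi)$.
On these graphs $\dot x$ vanishes only on the tori, and $\dot x>0$ for $0<x<a$. Each graph is
Lagrangian, being the product of a circle and an invariant surface in a planar energy level.

Now let $w$ be a small element of a finite-dimensional subspace
$\mathcal W\subset C_c^\infty(\{G>0\})$. The dynamics near $\{x\in a\Z\}$ is unchanged, and the
rest of each graph is reached from there in bounded time. The graphs therefore persist with the
same properties, and depend smoothly on $(\xi,w)$. We will take $P=P^u$. The two required norm
bounds hold when $\delta$ and $w$ are small.

\medskip\noindent\emph{Step 2: transverse intersections.}
Write $P^{u,s}=\nabla_qS^{u,s}$, with $S^u=\xi\cdot z$ at $x=0$ and $S^s=\xi\cdot z$ at $x=a$. The
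functions $S^{u,s}-\xi\cdot z$ are periodic in $z$, so
\[
\Gamma(z,\xi,w)=(S^u-S^s)\big|_{x=a/2}
\]
is a function of $z\in\T_k$. Its critical points give intersections of $W^u(\xi)$ and $W^s(\xi)$,
because the energy and the sign of $\dot x$ determine the remaining component of $p$.

We differentiate $\Gamma$ at $w=0$ in a direction $\tilde w$ supported in $\{0<x<a/2\}$. The
function $S^s$ does not change on $\{a/2\le x\le a\}$. Differentiating
$|\nabla S^u|^2/2+V_n=|\xi|^2/2$ gives the Melnikov formula
\[
\partial_w\Gamma(z,\xi,0)\,\tilde w=-\int_{-\infty}^0\tilde w(q_z(t))\,dt ,
\]
where $q_z$ is the orbit in $W^u(\xi)$ with $q_z(0)=(a/2,z)$. The pairs $(z,t)$ with $t<0$ are
coordinates on $\{0<x<a/2\}$. For small $\delta$ we have $k_i\cdot\dot q_z\ne0$ for all $i\le n$
with $i\ne j$. So, given $z_0$, there is $t_0<0$ with $G(q_{z_0}(t_0))>0$. Take
$\tilde w=g(z)h(t)$, supported near $(z_0,t_0)$, with $\int h=1$. The derivative above is then
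$-g$, whose $2$-jet at $z_0$ is arbitrary.

This argument applies on the compact set $\T_k\times\overline K$ for each $j\le n$. We can
therefore choose $\mathcal W$ so that
$w\mapsto(\nabla_z\Gamma,\nabla_z^2\Gamma)\in\R^2\times\R^3$ is a submersion near $w=0$, for all
$z$, $\xi$ and $j$. The jets of degenerate critical points form two submanifolds of $\R^5$, of
codimensions $3$ and $5$. By parametric transversality there are arbitrarily small $w$ such that,
for every $j\le n$, the pairs $(z,\xi)$ with $z$ a degenerate critical point form a relatively
closed submanifold of $\T_k\times K$ that is one-dimensional or empty. Fix such a $w$.

Call $\xi$ \emph{good} if $\Gamma(\cdot,\xi,w)$ has a nondegenerate critical point. Since this
function attains its minimum, Sard's theorem applied to $|\xi|$ on that submanifold gives:
\begin{equation}\label{e:good}
\text{for a.e.\ $r$, all $\xi\in K$ with $|\xi|=r$ are good, except for a locally finite set.}
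\end{equation}

\medskip\noindent\emph{Step 3: the trace is constant on each leaf.}
Let $\psi\in\cK$. The unions $W^{u,s}=\bigcup_{\xi\in K}W^{u,s}(\xi)$ are smooth hypersurfaces in
phase space. By Lemma~\ref{l:H1} and (S1), $\psi$ has a flow-invariant trace on $W^u$. For almost
every $\xi$, the restriction $u$ of this trace to $W^u(\xi)$ is invariant and belongs to
$H^{1/2}_{\rm loc}$.

The flow on the local unstable manifold of a planar hyperbolic periodic orbit is smoothly
linearizable, by asymptotic phase and Sternberg's theorem in one variable \cite{Ste}. Near its
torus, $W^u(\xi)$ thus has coordinates $(\vartheta,s)\in\T_k\times(-1,1)$ in which the flow is
$(\vartheta+t\xi,e^{\nu t}s)$ with $\nu>0$. For $b<1$, the integral
\[
\int_{\T_k}\int_{-b}^b\int_{-b}^b
\frac{|u(\vartheta,s)-u(\vartheta,s')|^2}{|s-s'|^2}\,ds\,ds'\,d\vartheta
\]
is finite, so it tends to $0$ with $b$. By invariance it does not depend on $b$. Hence it
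vanishes, and $u$ does not depend on $s$. For almost every $\xi$ the flow on $\T_k$ is ergodic, so
$u$ is constant near the torus. By invariance it is constant on all of $W^u(\xi)$.

The trace of $\psi$ on $W^u$ is therefore a function $f^u(\xi)$, and $f^u\in H^{1/2}_{\rm loc}(K)$.
In the same way, the trace on $W^s$ is a function $f^s(\xi)$.

\medskip\noindent\emph{Step 4: comparison of different leaves.}
Let $\xi$ be good, and let $m\in W^u(\xi)\cap W^s(\xi)$ lie over a nondegenerate critical point.
The tangent spaces of the two leaves at $m$ meet only in the direction of the flow, so they span
the five-dimensional space $\ker dH$. Since $dH\ne0$ on $T_mW^u$, the hypersurfaces $W^u$ and
$W^s$ meet transversally near $m$, along a four-dimensional manifold $J$.

Let $\theta^u$ and $\theta^s$ be the polar angles of the label $\xi$ on $W^u$ and on $W^s$.
Extend them smoothly to a neighbourhood of $m$. A vector in $T_mJ$ that is annihilated by $dH$,
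$d\theta^u$ and $d\theta^s$ is tangent to both leaves. It is thus a multiple of the flow
direction, on which $dx\ne0$. So $(x,H,\theta^u,\theta^s)$ are coordinates on $J$. Together with
defining functions $b^u,b^s$ of the two hypersurfaces, they form coordinates near $m$.

For almost every value of $(x,H,\theta^u,\theta^s)$, the function $\psi$ is $H^1$ in $(b^u,b^s)$.
Its traces on the two axes are the constants $f^u(H,\theta^u)$ and $f^s(H,\theta^s)$, where we
parametrize $\xi$ by energy and angle. By (S2) they agree. Since $\theta^u$ and $\theta^s$ vary
independently, $f^u$ depends only on the energy near every good $\xi$.

By \eqref{e:good}, $f^u$ is thus piecewise constant on $K\cap\{|\xi|=r\}$ for almost every $r$. By
(S1) and (S2), it is constant on each of the two arcs of this set.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{t:size}(c)]
Let $V_n$ be as in Proposition~\ref{p:web}, let $\mu_n$ be its Gibbs measure, and let $\mu_0$ be
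the Gibbs measure for $V=0$. Then $d\mu_n/d\mu_0\to1$ uniformly. Fix a unit vector $e$ and let
$\psi_n$ be a maximizer in \eqref{e:var}; one exists by Section~\ref{s:matrix}. Taking the part
that is odd in $p$ preserves $\cK$ and does not decrease the functional, so we may assume that
$\psi_n$ is odd. Then
\[
e\cdot D^*(V_n)e=\int e\cdot p\ \psi_n\,d\mu_n=\int|\nabla_p\psi_n|^2\,d\mu_n\le1 .
\]
By the Gaussian Poincar\'e inequality and Lemma~\ref{l:H1}, $(\psi_n)$ is bounded in
$H^1(\mu_0)$. It suffices to show that every weak limit point $\psi$ is zero. Such a limit is odd
and satisfies $p\cdot\nabla_q\psi=0$. Expanding in Fourier series in $q$ shows that
$\psi=\psi(p)$.

Fix $k=k_j$, and let $P_n$ be the corresponding map for $V_n$. The maps
\[
(q,\ \xi+yk)\longmapsto(q,\ P_n(q,\xi)+yk),\qquad \xi\in k^\perp,\quad y\in\R,
\]
converge to the identity in $C^1$, locally on $\{0<x<a/2,\ \xi_1\ne0\}$. Along the subsequence,
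the compositions of $\psi_n$ with these maps thus converge to $\psi$ weakly in $H^1_{\rm loc}$.
Their traces on $\{y=0\}$ converge in $L^2_{\rm loc}$. By Proposition~\ref{p:web}, the trace of
$\psi$ on $k^\perp$ depends only on $|\xi|$ and $\sgn\xi_1$. By (S1) and (S2) it depends only on
$|\xi|$. Being odd, it vanishes.

So $\psi$ has zero trace on all the planes $k_j^\perp$. On almost every circle around the $p_3$
axis, $\psi$ is $H^1$, hence continuous, and these planes meet the circle in a dense set.
Therefore $\psi=0$.
\end{proof}

\section{The Joint Limit: Arbitrary Scalings}\label{s:joint}

We return to a fixed potential in any dimension. Put
\[
X_t=(q,p)(\tau_\gamma t)\in\T^d\times\R^d,\qquad
Y_t=\ell_\gamma^{-1}\bigl(q(\tau_\gamma t)-q(0)\bigr)\in\R^d .
\]
Then $X$ has semigroup $\cP_t$, and $q^{\eps,\gamma}(t)=\eps Y_{t/\eps^2}$. In this section
$\|\cdot\|_r$ denotes the $L^r$ norm of a random variable.

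\begin{lemma}\label{l:moments}
For any initial point with momentum $p_0$,
\begin{equation}\label{e:moments}
\|p(\tau_\gamma t)\|_4\le C(1+e^{-t/2}|p_0|),\qquad
\Bigl\|\sup_{s\le t}|Y_s|\Bigr\|_4\le C(1+|p_0|+t).
\end{equation}
Moreover, the law of $X_t$ converges to $\mu$ in total variation as $t\to\infty$, uniformly in
$\gamma>0$ and in initial points with $|p_0|\le R$, for each $R$.
\end{lemma}

\begin{proof}
We have $L_\gamma H^2=2H(d-|p|^2)+2|p|^2\le-2H^2+C$. Since $\gamma\tau_\gamma\ge1$, this gives the
first bound. For $\gamma\le1$ the second follows from $Y_t=\int_0^tp(\tau_\gamma s)\,ds$. For
$\gamma\ge1$, integrating \eqref{e:lang} gives
\[
\gamma^{-2}\dot Y_t+Y_t=\gamma^{-1}p_0-\int_0^t\nabla V(q(\gamma s))\,ds
+\sqrt{2/\gamma}\;W(\gamma t).
\]
By variation of constants, $\sup_{s\le t}|Y_s|$ is at most the supremum over $[0,t]$ of the
modulus of the right side. This proves \eqref{e:moments}.

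Split the law of $X_1$ into its parts on $\{|p|>r\}$ and $\{|p|\le r\}$. The first has mass at
most $C(1+R)^4r^{-4}$. By Proposition~\ref{p:density}, the second has a density with respect to
$\mu$ whose $L^2(\mu)$ norm is at most $C_r$. By \eqref{e:gap} and duality, the total variation
distance at time $1+t$ is at most $C(1+R)^4r^{-4}+C_re^{-ct}$. Let $t\to\infty$ and then
$r\to\infty$.
\end{proof}

\begin{lemma}\label{l:mart}
If $X_0$ has law $\mu$, there is a continuous martingale $M$ with $M_0=0$ such that, for all
$t\ge0$ and $\gamma>0$,
\[
\Bigl\|\sup_{s\le t}|Y_s-M_s|\Bigr\|_4\le C(1+t)^{1/4},\qquad
\bigl\|\scal{M}_t-2t\gamma D_\gamma\bigr\|_2\le C(1+t)^{1/2}.
\]
\end{lemma}

\begin{proof}
The operator $f\mapsto\cP_tf-\int f\,d\mu$ has norm at most $2$ on $L^\infty$. By interpolation
with \eqref{e:gap}, it has norm at most $Ce^{-ct/2}$ on $L^4(\mu)$. So $L_\gamma^{-1}$ has norm at
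most $C\gamma\tau_\gamma$ on the centred functions of $L^4(\mu)$. It follows that
$g=\phi_\gamma/(\gamma\ell_\gamma)$ satisfies $\|g\|_{L^4(\mu)}\le C$. This is immediate for
$\gamma\le1$. For $\gamma\ge1$ it follows from $\phi_\gamma=p+\gamma^{-1}L_\gamma^{-1}\nabla V$.

By It\^o's formula and $\tau_\gamma=\gamma\ell_\gamma^2$,
\[
M_t:=Y_t+g(X_t)-g(X_0)=\sqrt2\int_0^t\nabla_p\phi_\gamma(X_s)\,d\tilde W_s
\]
for a standard Brownian motion $\tilde W$. By Lemma~\ref{l:weak}, $M$ is a square integrable
martingale with $\E\scal{M}_t=2t\gamma D_\gamma$. Its definition and \eqref{e:moments} give
$\|M_1\|_4\le C$. The Doob and Burkholder--Davis--Gundy inequalities then yield
\[
\Bigl\|\sup_{s\le1}|M_s|\Bigr\|_4\le C,\qquad \|\scal{M}_1\|_2\le C .
\]
Hence $\|\sup_{s\le1}|g(X_s)|\|_4\le C$. Summing fourth moments over unit intervals gives the
first claim.

The increments $A_j=\scal{M}_{j+1}-\scal{M}_j$ form a stationary sequence that is bounded in
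$L^2$. By the Markov property and \eqref{e:gap}, each entry satisfies
$|\mathrm{Cov}(A_0,A_j)|\le Ce^{-c(j-1)}$ for $j\ge1$. Summing the covariances gives the second
claim for integer $t$. A remaining fraction of an interval contributes at most $C$.
\end{proof}

\begin{proposition}\label{p:seq}
Consider sequences $\eps_n\to0$ and $\gamma_n>0$, initial points with momenta $p_n$, and matrices
$N_n$ with $|N_n|\ge1$. Suppose that
\[
N_n(\gamma_nD_{\gamma_n})N_n^{\mathsf T}\to\Sigma,\qquad \eps_n|N_n|^2\to0,\qquad
\eps_n|N_n|\,|p_n|\to0 .
\]
Then $N_nq^{\eps_n,\gamma_n}$ converges weakly to $\sqrt{2\Sigma}\,W$.
\end{proposition}

\begin{proof}
First start the process from $\mu$. By Lemma~\ref{l:mart}, $N_nq^{\eps_n,\gamma_n}$ differs from
the martingale $\eps_nN_nM_{t/\eps_n^2}$ by $O(\eps_n^{1/2}|N_n|)$ in $L^4$, uniformly on $[0,T]$.
The bracket of this martingale differs from $2tN_n(\gamma_nD_{\gamma_n})N_n^{\mathsf T}$ by
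$O(\eps_n|N_n|^2)$ in $L^2$. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives
the convergence.

For the given initial points, put $s_n=2\log(1+|p_n|)+\eps_n^{-1/2}$. By \eqref{e:moments}, the
laws of $X$ at the times $2\log(1+|p_n|)$ are tight. By Lemma~\ref{l:moments}, the law of
$X_{s_n}$ therefore tends to $\mu$ in total variation. Hence
$\eps_nN_n(Y_{s_n+t/\eps_n^2}-Y_{s_n})$ converges weakly to $\sqrt{2\Sigma}\,W$. The time shift
$\eps_n^2s_n$ tends to $0$. So does the initial part of the path, because
\[
\eps_n|N_n|\,\Bigl\|\sup_{s\le s_n}|Y_s|\Bigr\|_4\le C\eps_n|N_n|(1+|p_n|+s_n)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We proved \eqref{e:limits} in Section~\ref{s:matrix}. If \eqref{e:uniform} failed along some
sequence, we could pass to a subsequence on which the bounded matrices $\gamma_nD_{\gamma_n}$
converge. This would contradict Proposition~\ref{p:seq} with $N_n=I$. The last assertion follows
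by conditioning on the initial point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:alpha}]
Condition on the initial point, and apply Proposition~\ref{p:seq} with $\eps=\gamma^\alpha$ and
$N=(\gamma D_\gamma)^{-1/2}$. Its hypotheses hold because Theorem~\ref{t:size}(b) gives
$1\le|N|^2\le C\gamma^{-\alpha/2}$.
\end{proof}

\section{Bounds on the Transition Density}\label{s:density}

It remains to prove Proposition~\ref{p:density}. In this section all norms and scalar products
refer to Lebesgue measure on $\T^d\times\R^d$.

\subsection{Bounds for $\gamma\ge1$}

Let $X^0$ be the process with $V=0$. At physical time $\gamma$, the pairs $(q_i,p_i)\in\R^2$ are
independent and Gaussian. Their covariance is positive definite, is continuous in $\gamma$, and
tends to $\mathrm{diag}(2,1)$ as $\gamma\to\infty$. So the density $\rho^0$ of $X^0_1$ is bounded,
uniformly in $\gamma\ge1$ and in the initial point. The Girsanov density $Z$ that adds the force
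$-\nabla V$ on the physical time interval $[0,\gamma]$ satisfies
$\E Z^2\le\exp(\|\nabla V\|_\infty^2/2)$. The density of $X_1$ is
$\rho=\rho^0\,\E[Z\mid X^0_1=\cdot\,]$, and hence $\|\rho\|^2\le\|\rho^0\|_\infty\,\E Z^2\le C$.

\subsection{Bounds for $\gamma\le1$}

We use a time-weighted functional as in \cite{Her,HP}, but we keep its dissipation, which controls
the full gradient uniformly in $\gamma$. We then apply Nash's inequality and a standard
extrapolation argument; compare \cite{VSC}.

Let the initial law have a smooth compactly supported density. The density $\rho_t$ of $X_t$ is
then smooth and rapidly decreasing, together with its derivatives. The function
$u_t=e^{-td/2}\rho_t$ solves
\[
\partial_tu=(\Delta_p+\mathcal T)u,\qquad \mathcal T=-\gamma^{-1}\cA+p\cdot\nabla_p+d/2 .
\]
The operator $\mathcal T$ is antisymmetric, so $\|u_t\|$ is nonincreasing. Also
$\|u_t\|_{L^1}\le1$. The gradients $A=\nabla_pu$ and $B=\nabla_qu$ satisfy
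\[
\partial_tA=(\Delta_p+\mathcal T)A-\gamma^{-1}B+A,\qquad
\partial_tB=(\Delta_p+\mathcal T)B+\gamma^{-1}(\nabla^2V)A .
\]
For $t\le1$ and a small $\delta>0$, put $s=\delta t$ and
\[
\mathcal E(t)=\|u\|^2+\gamma\bigl(s\|A\|^2+s^2\scal{A,B}+s^3\|B\|^2\bigr)\ge0 .
\]
Differentiation gives
\begin{align*}
\mathcal E'={}&-\bigl(2\|A\|^2+2s\scal{A,B}+s^2\|B\|^2\bigr)\\
&-2\gamma s\bigl(\|\nabla_pA\|^2+s\scal{\nabla_pA,\nabla_pB}+s^2\|\nabla_pB\|^2\bigr)\\
&+s^2\scal{A+2sB,(\nabla^2V)A}+\gamma s\scal{A,2A+sB}\\
&+\gamma\delta\bigl(\|A\|^2+2s\scal{A,B}+3s^2\|B\|^2\bigr).
\end{align*}
Let $Q=\|A\|^2+s^2\|B\|^2$. The first line is at most $-Q/3$, the second is nonpositive, and the
last two are at most $C\delta Q$. For a small $\delta$ independent of $\gamma$ we get
$\mathcal E'\le-Q/4$, and therefore
\[
\int_0^1t^2\|\nabla u_t\|^2\,dt\le C\|u_0\|^2 .
\]

Let $t\le1$, and apply this estimate to the solution started at time $t/2$. It provides
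$t'\in[3t/4,t]$ with $\|u_{t'}\|_{H^1}\le Ct^{-3/2}\|u_{t/2}\|$. Nash's inequality in dimension
$2d$ reads $\|u\|\le C\|u\|_{H^1}^\theta\|u\|_{L^1}^{1-\theta}$, with $\theta=d/(d+1)$. Hence
\[
\|u_t\|\le\|u_{t'}\|\le Ct^{-3\theta/2}\|u_{t/2}\|^\theta .
\]
The finite number $N=\sup_{t\le1}t^{3d/2}\|u_t\|$ thus satisfies $N\le CN^\theta$. So
$\|\rho_1\|\le C$, whatever the initial density. Now let the initial law tend to a point mass. The
law at time $1$ converges weakly, and the bound passes to the limit. This proves
Proposition~\ref{p:density}. \qed

\end{document}
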